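\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand\cc{\mathbb{C}}
\newcommand\qq{\mathbb{Q}}
\newcommand\zz{\mathbb{Z}}
\newcommand\pp{\mathbb{P}}
\newcommand\oo{\mathcal{O}}
\newcommand\Mb{\overline{M}}
\newcommand\cC{\mathcal{C}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cX{\mathcal{X}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\vir{{\rm vir}}
\newcommand\Ob{{\rm Ob}}
\newcommand\ob{{\rm ob}}
\newcommand\At{{\rm At}}
\DeclareMathOperator\Eu{Eu}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\rk{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\begin{document}

\title[Gromov-Witten invariants as weighted Euler characteristics]{Gromov-Witten invariants of Calabi-Yau threefolds as weighted Euler characteristics}
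\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the obstruction cone of the space of stable maps to a Calabi-Yau threefold determines a conic Lagrangian cycle over the Chow variety. In every genus and curve class, this gives a constructible function whose weighted Euler characteristic is the Gromov-Witten invariant. We then prove that the Gromov-Witten/stable pairs correspondence holds at each point of the Chow variety, with this function on one side and the Behrend function on the other.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Calabi-Yau threefold, that is, a smooth quasi-projective complex threefold with a nowhere vanishing $3$-form $\Omega$. When $X$ is projective, the curves in a class $0\ne\beta\in H_2(X,\zz)$ are counted by the Gromov-Witten invariants and by the stable pair invariants,
\[N_{g,\beta}=\deg[\Mb_g(X,\beta)]^\vir,\qquad P_{n,\beta}=\deg[P_n(X,\beta)]^\vir .\]
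The correspondence between them, conjectured in \cite{mnop,pt1} and proved by Pardon \cite{pardon}, reads
\begin{equation}\label{mnop}
\exp\Big(\sum_{\beta,g}N_{g,\beta}u^{2g-2}v^\beta\Big)=1+\sum_{\beta,n}P_{n,\beta}q^nv^\beta,\qquad -q=e^{iu}.
\end{equation}

Behrend \cite{behrend} proved that the virtual count attached to a symmetric obstruction theory is an Euler characteristic weighted by a constructible function. So the right side of \eqref{mnop} is assembled from contributions of individual curves. Let $Z_\beta$ be the Chow variety of compact effective $1$-cycles of class $\beta$, let $\rho\colon P_n(X,\beta)\to Z_\beta$ be the cycle map, and let $\nu_P$ be the Behrend function. The contribution of a cycle $z$ is
\[P_{n,z}=\chi(\rho^{-1}(z),\nu_P).\]
Pandharipande and Thomas \cite{pt2} used these numbers to define the BPS invariants of a single curve. Maulik \cite{maulik} related stable pairs on a fixed planar curve to HOMFLY polynomials. Maulik and Toda \cite{mt} stated the local form of their conjecture on Gopakumar-Vafa invariants in terms of $P_{n,z}$.

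This raises the question of whether Gromov-Witten theory has its own weight function, and whether \eqref{mnop} holds one curve at a time. The obstruction theory of stable maps is not symmetric, and the Behrend function of $\Mb_g(X,\beta)$ gives the wrong weights (Example~\ref{cubic}). Gromov-Witten contributions have been studied for isolated curves \cite{fp,bkl} and for curves fixed by a torus \cite{bp}. The strongest general result is that of Pardon, who compares the two virtual classes in the homology of the space of cycles, also in families. A homology class does not assign a number to a curve which moves. To our knowledge, no such assignment has been constructed from stable maps.

We answer both parts of the question. In Definition~\ref{weight} we construct from the obstruction cone of $\Mb_g(X,\beta)$ a constructible function $\nu_g\colon Z_\beta\to\qq$. Sheaves play no role in the construction, and $X$ need not be projective.

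\begin{thm}\label{main1}
If $Z_\beta$ is compact, for instance if $X$ is projective, then for all $g$
\[N_{g,\beta}=\chi(Z_\beta,\nu_g).\]
\end{thm}

For the second result, take a symbol $v^z$ for each effective cycle $z$, with $v^zv^{z'}=v^{z+z'}$. A cycle has finitely many effective subcycles, so the exponential below makes sense.

\begin{thm}[Pointwise GW/PT correspondence]\label{main2}
Let $X$ be any Calabi-Yau threefold. For each compact effective $1$-cycle $z\neq0$, the series $\sum_nP_{n,z}q^n$ is a rational function, and
\[\exp\Big(\sum_{z\ne0}\sum_{g\ge0}\nu_g(z)u^{2g-2}v^z\Big)=1+\sum_{z\ne0}\sum_nP_{n,z}q^nv^z,\qquad -q=e^{iu}.\]
In particular, $\nu_g(z)$ depends only on an analytic neighborhood of the support $|z|$ in $X$.
\end{thm}

The cycle $z$ may have arbitrary singularities and multiplicities. We also show that the residue invariants for a torus preserving $\Omega$ are weighted Euler characteristics of the set of fixed cycles (Proposition~\ref{torus}).

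The construction rests on two facts. First, each covector on the projective space of Chow forms comes from a first order deformation of a neighborhood of the curve, and hence gives an obstruction class. Second, the covectors whose obstruction classes lie in the obstruction cone form an isotropic set. The second fact replaces the symmetry used by Behrend. Its proof is related to the semiregularity argument of Bloch \cite{bloch} and to the cosection argument of Kiem and Li \cite{kl}. For Theorem~\ref{main2} we integrate these deformations by regluing, as in \cite{pardon}. We show that our Lagrangian cycles are specializations of the virtual classes of the resulting family, and we apply Pardon's theorem to that family. Thus Theorem~\ref{main2} strengthens \eqref{mnop} but does not give an independent proof of it.

Section~\ref{chow} collects what we need about Lagrangian cycles and Chow forms. Section~\ref{cones} proves the isotropy statement. In Section~\ref{function} we define $\nu_g$ and prove Theorem~\ref{main1}, and in Section~\ref{comparison} we prove Theorem~\ref{main2}. Section~\ref{examples} treats torus actions and two examples.

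\section{Lagrangian Cycles and Chow Forms}\label{chow}

Homology means Borel-Moore homology with rational coefficients. For a constructible function $\nu$ on $S$ we write $\chi(S,\nu)=\sum_cc\,\chi(\nu^{-1}(c))$. We denote by $\Delta$ a disc with coordinate $s$.

\subsection{Lagrangian cycles}
Let $A$ be a smooth variety of dimension $r$. A conic constructible subset of $T^*A$ is \emph{isotropic} if the Liouville $1$-form vanishes on its smooth locus. Its closure is then isotropic of dimension at most $r$, and the components of dimension $r$ are conormal varieties $T^*_SA$. A \emph{Lagrangian cycle} is a rational combination of conormal varieties. The rule
\[\Eu\Big(\sum a_S[T^*_SA]\Big)=\sum(-1)^{\dim S}a_S\Eu_S,\]
where $\Eu_S$ is the local Euler obstruction, is a bijection from Lagrangian cycles to constructible functions. It is local in the analytic topology and applies to analytic cycles as well.

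The following construction is used throughout. Let $M$ be a Deligne-Mumford stack with a proper map $\rho\colon M\to A$. Let $E$ be a vector bundle on $M$, and let $C\subset E$ be a cycle of dimension $\rk E$. Given a continuous linear map $\sigma\colon\rho^*T^*A\to E$, put
\[K(\sigma)=\{(\rho(x),\alpha)\in T^*A: x\in M,\ \sigma_x(\alpha)\in C\}.\]
On $C\times_AT^*A$, the pullback of $E$ has the section $(e,\alpha)\mapsto e-\sigma(\alpha)$. Its zero set maps properly onto $K(\sigma)$. We cap the localized Euler class of this section with the fundamental cycle and push forward, obtaining
\[\lambda(C,\sigma)\in H_{2r}(K(\sigma)).\]
If $K(\sigma)$ lies in a closed isotropic set $\Lambda$, the image of this class in $H_{2r}(\Lambda)$ is a Lagrangian cycle. That cycle is constant along any homotopy of $\sigma$ for which $K(\sigma)$ stays in $\Lambda$.

\begin{lem}\label{zero}
Let $0^!$ denote intersection with the zero section. Then $0^!\lambda(C,\sigma)=\rho_*0^![C]$ in $H_0(\rho(M))$.
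\end{lem}
\begin{proof}
The left side is the pushforward of the localized Euler class of the section $(e-\sigma(\alpha),\alpha)$ of $E\oplus T^*A$ on $C\times_AT^*A$. Scaling $\sigma$ to zero does not change the zero set of this section. For $\sigma=0$ we get the right side.
\end{proof}

The next theorem goes back to MacPherson \cite{mac} and Kashiwara. See \cite{kennedy}, \cite[Chapter IX]{ks} and \cite[\S4]{behrend}.

\begin{thm}\label{index}
The map $\Eu$ commutes with exterior products, and the following hold.
\begin{enumerate}
\item If a Lagrangian cycle $L$ lies over a compact subset of $A$, then $\deg0^!L=\chi(A,\Eu L)$.
\item Let $\mu\colon A'\to A$ be a morphism of smooth varieties, and let $L\subset T^*A'$ be a Lagrangian cycle lying over a closed set which is proper over $A$. Then $K(d\mu^*)$ is isotropic, and the cycle $\mu_*L=\lambda(L,d\mu^*)$ satisfies
\[\Eu(\mu_*L)(z)=\chi(\mu^{-1}(z),\Eu L).\]
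\end{enumerate}
\end{thm}

\subsection{Chow forms}
Fix a locally closed embedding $X\subset\pp^N$. The Chow form $F_z(\ell,a)$ of a $1$-cycle $z$ is a polynomial in two linear forms $\ell,a$ on $\pp^N$, defined up to a scalar. It vanishes exactly when $|z|$ meets $\{\ell=a=0\}$ \cite[Chapters 3 and 4]{gkz}. This embeds $Z_\beta$ in the projective space $\pp_\beta$ of forms of degree $\deg\beta$ on the Grassmannian. We fix an open set $A\subset\pp_\beta$ in which $Z_\beta$ is closed, and put $r=\dim A$.

\begin{defn}
For a triple $\tau=(\ell,a,b)$ of nonzero linear forms, let
\[U_\tau=X\setminus\{\ell=ab=0\},\qquad \phi_\tau=\frac{F(\ell,a)}{F(\ell,b)},\qquad\omega_\tau=d\log\frac\ell b\wedge d\log\frac ab .\]
Here $\phi_\tau$ is a rational function of $[F]\in\pp_\beta$. We view $\omega_\tau$ as a \v Cech cocycle for the cover of $U_\tau$ by $\{\ell\ne0\}$ and $\{ab\ne0\}$. Define $\xi_\tau\in H^1(U_\tau,T_X)$ by $\iota_{\xi_\tau}\Omega=[\omega_\tau]$. We say that $\tau$ is \emph{defined at} $z$ if $|z|\subset U_\tau$.
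\end{defn}

Suppose $\tau$ is defined at $z$. Then $z$ meets the hyperplane $\ell=0$ in a $0$-cycle $\sum n_pp$, whose Chow form is $F_z(\ell,\cdot)$. Hence
\begin{equation}\label{poisson}
\phi_\tau(z)=\prod_p\big(a(p)/b(p)\big)^{n_p}.
\end{equation}

\begin{lem}\label{span}
The covectors $d\log\phi_\tau$, for $\tau$ defined at $z$, span $T^*_zA$.
\end{lem}
\begin{proof}
Let $\dot F$ represent a tangent vector killed by all of them. Then the rational function $\dot F(\ell,a)/F_z(\ell,a)$ does not depend on $a$. It is symmetric in $\ell$ and $a$, so it is constant. Thus $\dot F$ represents zero.
\end{proof}

Let $\pi\colon\cC\to B$ be a flat family of compact nodal curves over a complex manifold of dimension $m$. Put $\omega_\cC=\pi^*K_B\otimes\omega_\pi$. There are a natural map $\Omega^{m+1}_\cC\to\omega_\cC$ and an $\oo_B$-linear trace
\[\Tr\colon R^1\pi_*\omega_\cC\to K_B,\]
and the trace is compatible with base change. We normalize it to be the sum of residues. The following is a form of Abel's theorem.

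\begin{lem}\label{abel}
Let $B=\Delta$, let $f\colon\cC\to U_\tau$ be holomorphic, and put $z_s=f_*[\cC_s]$. Then $\Tr f^*[\omega_\tau]=d\log\phi_\tau(z_s)$.
\end{lem}
\begin{proof}
Both sides are holomorphic, so we may work near a general $s$. There the normalization of $\cC$ is smooth over $\Delta$, and the trace is a sum over its components. On a component whose fibers are contracted, $f$ has rank at most one, so $f^*\omega_\tau=0$. On the other components, the divisor of $f^*\ell$ is a sum $\sum n_jp_j(s)$ of sections. The residue of $f^*\omega_\tau$ along $p_j$ is $n_j\,d\log(a/b)(f(p_j(s)))$. Now use \eqref{poisson}.
\end{proof}

\section{Obstruction Cones}\label{cones}

Let $\Mb'_g(X,\beta)$ be the space of stable maps from possibly disconnected curves with $\chi(\oo)=1-g$ and no contracted connected component. From now on $M$ denotes $\Mb_g(X,\beta)$, $\Mb'_g(X,\beta)$ or $P_n(X,\beta)$. Taking Chow forms gives a proper morphism $\rho\colon M\to A$ with image in $Z_\beta$ \cite{km}.

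Let $x\in M$, and let $\tau$ be defined at $\rho(x)$. The class $\xi_\tau$ is a first order deformation of $U_\tau$. We write $\ob(\tau)\in\Ob_x$ for the obstruction to deforming $x$ along it. For a stable map $f\colon\Sigma\to X$ we take
\[\Ob_x=H^1(\Sigma,f^*T_X),\qquad\ob(\tau)=f^*\xi_\tau.\]
For a stable pair with complex $I$, we have by \cite{ht}
\[\Ob_x={\rm Ext}^2(I,I)_0,\qquad\ob(\tau)=\iota_{\xi_\tau}\At(I),\]
where $\At$ is the Atiyah class. This makes sense because the traceless complex $R\mathcal{H}om(I,I)_0$ is supported on the curve.

Choose a vector bundle $E$ on $M$ with a surjection onto the sheaf $\Ob$. It contains the \emph{obstruction cone} $C$, of dimension $\rk E$, and $[M]^\vir=0^![C]$ \cite{bf}. Each fiber $C_x$ is the preimage of a cone in $\Ob_x$.

We will use the usual local description. Locally $M$ is the zero locus of a section $\kappa$ of an extension of $E$ to a smooth space $Y$, and $C$ is the normal cone of $M$ in $Y$. In other words, $C$ is the fiber over $\epsilon=0$ of
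\begin{equation}\label{D}
D=\overline{\{(y,\kappa(y)/\epsilon,\epsilon):y\in Y,\ \epsilon\in\cc^*\}}.
\end{equation}
If $\kappa$ pulls back to $t^ke$ under a map to $Y$, then $e|_{t=0}$ represents the obstruction to extending the resulting family from $t^k=0$ to $t^{k+1}=0$. For stable maps we take $Y$ smooth over the stack of prestable curves. The obstruction is then to extending the map over the given family of curves.

\begin{prop}\label{key}
For every holomorphic disc $s\mapsto x_s$ in $M$, there are linear forms $\theta_s\colon\Ob_{x_s}\to\cc$ with the following properties.
\begin{enumerate}
\item If $\tau$ is defined at $\rho(x_s)$, then $\theta_s(\ob(\tau))=\frac{d}{ds}\log\phi_\tau(\rho(x_s))$.
\item If $s\mapsto e_s\in C_{x_s}$ is holomorphic, then $\theta_s(e_s)=0$.
\end{enumerate}
\end{prop}

We treat the two kinds of moduli space in turn.

\subsection{Stable maps}

\begin{lem}\label{arc}
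Let $s\mapsto(x_s,e_s)$ be a holomorphic disc in $C$. After replacing $\Delta$ by a suitable small disc inside it, there are an integer $k\geq1$ and a holomorphic map $y\colon\Delta\times\Delta\to Y$ such that
\[y(s,0)=x_s,\qquad\kappa(y(s,t))\equiv t^ke_s\pmod{t^{k+1}}.\]
\end{lem}
\begin{proof}
Take a resolution of \eqref{D} on which $\epsilon=0$ has normal crossings. It is proper and surjective over $D$, so some small disc inside $\Delta$ lifts to it. We may assume that the lift lies in one stratum of the divisor. In suitable coordinates $\epsilon=\epsilon_1^{k_1}\cdots\epsilon_j^{k_j}$, where every $\epsilon_i$ vanishes on the lift. Move the lift by setting all $\epsilon_i$ equal to $t$ and keeping the other coordinates. Then $\epsilon=t^k$ with $k=\sum k_i$, and the projection to $Y$ is the required map.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key} for stable maps]
The disc gives a family $f\colon\cC_0\to X$ over $\Delta$. For a local section $e$ of $f^*T_X$, let $f^*\iota_e\Omega$ denote the $2$-form $\Omega(e,df,df)$ on $\cC_0$. For a section $e$ of $R^1\pi_*f^*T_X$, define
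\[\theta(e)\,ds=\Tr(f^*\iota_e\Omega).\]
This is $\oo_\Delta$-linear, and $R^1\pi_*$ commutes with base change. So it gives a linear form $\theta_s$ on each $\Ob_{x_s}$. Property (1) is Lemma~\ref{abel}.

The function $\theta_s(e_s)$ in (2) is holomorphic, so we may pass to the disc of Lemma~\ref{arc}. The map $y$ gives a flat family $\cC\to\Delta\times\Delta$ extending $\cC_0$, and an extension of $f$ modulo $t^k$. On a fine open cover of $\cC$, extend it further to holomorphic maps $f_i$ to $X$. In local coordinates on $X$,
\[f_j=f_i+t^ke_{ij},\]
and up to sign the cocycle $e_{ij}|_{t=0}$ represents $e_s$. Differentiating gives $df_j\equiv df_i+kt^{k-1}e_{ij}\,dt$ modulo $t^k$. Therefore, in $\omega_\cC$,
\[f_j^*\Omega-f_i^*\Omega=t^{k-1}c_{ij},\qquad c_{ij}\equiv k\,dt\wedge f^*\iota_{e_{ij}}\Omega\pmod t.\]
By flatness, $t$ is not a zero divisor on $\omega_\cC$. So $(c_{ij})$ is a cocycle, and its product with $t^{k-1}$ is a coboundary. Hence the holomorphic $2$-form $\Tr(c_{ij})$ on $\Delta\times\Delta$ is killed by $t^{k-1}$, and so it is zero. Along $t=0$ this form is $\pm k\,\theta_s(e_s)\,dt\wedge ds$, which proves (2).
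\end{proof}

\subsection{Stable pairs}
Let $M=P_n(X,\beta)$. Serre duality and $\Omega$ identify $\Ob$ with $\Omega_M$ \cite{pt1}. Choose a closed embedding of $M$ in a smooth variety $A'$ and take $E=T^*A'|_M$. Behrend \cite[\S4]{behrend} proved that
\begin{equation}\label{beh}
C\subset T^*A'\text{ is a Lagrangian cycle, and }\Eu[C]=\nu_P.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{key} for stable pairs]
Let $\theta_s$ be evaluation on the velocity of the disc. Property (2) says that the Liouville form vanishes on every disc in $C$, which follows from \eqref{beh}. We prove (1) up to a universal nonzero constant, which we then absorb into the identification $\Ob\simeq\Omega_M$. The computation is the local form of the infinitesimal Abel-Jacobi map of \cite{bufl}.

Let $I$ be the complex on $X\times\Delta$ given by the disc. Let $\Gamma$ be the $2$-dimensional cycle swept out by the $\rho(x_s)$. Since $\det I$ is trivial, $\At(I)$ takes values in $R\mathcal{H}om(I,I)_0$, which is supported on $|\Gamma|$. So we have a class with supports
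\[\gamma=\tfrac12\tr\At(I)^2\in H^2_{|\Gamma|}(X\times\Delta,\Omega^2).\]

We claim that $\gamma$ is a universal nonzero multiple of the cycle class $[\Gamma]$. As $|\Gamma|$ has codimension two, such classes are sections of the sheaf $\mathcal{H}^2_{|\Gamma|}(\Omega^2)$ and are determined at general points of $|\Gamma|$. At such a point, in local coordinates, $I$ is the ideal of a flat family of finite subschemes of $\cc^2$. Both classes are then pulled back from the universal subscheme over ${\rm Hilb}^m(\cc^2)$. That subscheme is irreducible, and at its general point it is a family of single reduced points. This reduces the claim to the ideal of $0\in\cc^2$. There $\gamma$ is invariant under $GL_2$, hence is a multiple of the class of the point. The multiple is nonzero because the ideal of a point of $\pp^2$ has ${\rm ch}_2\neq0$.

Write $\At(I)=\At_X+\dot x\,ds$, where $\dot x\in{\rm Ext}^1(I_s,I_s)_0$ is the velocity. Up to universal signs,
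\[\theta_s(\ob(\tau))=\int_X\Omega\wedge\tr(\dot x\circ\iota_{\xi_\tau}\At_X)=\int_X[\omega_\tau]\wedge\tr(\dot x\circ\At_X),\]
where the integrands have compact support in $U_\tau$. The factor $\tr(\dot x\circ\At_X)$ is the coefficient of $ds$ in $\gamma$. By the claim, $\theta_s(\ob(\tau))\,ds$ is a universal multiple of the trace of $[\omega_\tau]$ along $\Gamma\to\Delta$. Near a general $s$ we compute this trace on the normalizations of the components of $\Gamma$, taken with their multiplicities. Lemma~\ref{abel} gives (1) there, and continuity gives it everywhere.
\end{proof}

\section{The Weight Function}\label{function}

For $x\in M$, let $R_x\subset T^*_{\rho(x)}A\oplus E_x$ be the span of the pairs $(d\log\phi_\tau,e)$, where $\tau$ is defined at $\rho(x)$ and $e$ is any lift of $\ob(\tau)$. These pairs depend algebraically on $x$ and $\tau$, and a bounded number of them span $R_x$. So the union $R$ of the $R_x$ is constructible. Let $\Lambda_M\subset T^*A$ be the closure of
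\[\{(\rho(x),\alpha):(\alpha,e)\in R_x\text{ for some }e\in C_x\}.\]

\begin{lem}\label{iso}
The set $\Lambda_M$ is isotropic.
\end{lem}
\begin{proof}
It is conic. By generic smoothness, a tangent vector at a general point of a component of $\Lambda_M$ lifts to a holomorphic disc $(x_s,\alpha_s,e_s)$ in $R$ with $e_s\in C$. The Liouville form on this vector is $\alpha_s(\frac d{ds}\rho(x_s))$. By Proposition~\ref{key}(1) and linearity, this equals $\theta_s(e_s)$. It vanishes by Proposition~\ref{key}(2).
\end{proof}

Call a continuous linear map $\sigma\colon\rho^*T^*A\to E$ \emph{admissible} if its graph lies in $R$. Such maps exist locally by Lemma~\ref{span}. Each $R_x$ is a linear space, so admissibility is preserved by convex combinations. Thus a partition of unity gives a global admissible map. We have $K(\sigma)\subset\Lambda_M$ for every admissible $\sigma$. By convexity and Lemma~\ref{iso}, the Lagrangian cycle $\lambda(C,\sigma)$ does not depend on $\sigma$. It does not depend on $E$ either, since the cone pulls back under a surjection of vector bundles over $\Ob$.

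\begin{defn}\label{weight}
Let $\lambda_M=\lambda(C,\sigma)$ for an admissible $\sigma$. The \emph{Gromov-Witten weight function} in genus $g$ is
\[\nu_g=\Eu\lambda_{\Mb_g(X,\beta)}\colon Z_\beta\to\qq.\]
We write $\nu_g'$ for the function defined in the same way by $\Mb_g'(X,\beta)$.
\end{defn}

\begin{proof}[Proof of Theorem~\ref{main1}]
Lemma~\ref{zero} gives $0^!\lambda_M=\rho_*[M]^\vir$. Take degrees and apply Theorem~\ref{index}(1).
\end{proof}

For stable pairs the construction recovers the usual weights.

\begin{prop}\label{pairs}
If $M=P_n(X,\beta)$, then $(\Eu\lambda_M)(z)=P_{n,z}$.
\end{prop}
\begin{proof}
Choose the smooth variety $A'\supset M$ so that $\rho$ extends to it, and take $E=T^*A'|_M$. By \eqref{beh} and Theorem~\ref{index}(2), it suffices to show that $\lambda(C,\sigma)=\lambda(C,d\rho^*)$ for an admissible $\sigma$. Consider the set of $(\rho(x),\alpha)$ such that
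\[c\,e+(1-c)\,d\rho^*\alpha\in C_x\quad\text{for some }c\in\cc\text{ and }(\alpha,e)\in R_x.\]
It is constructible and conic. Along a disc, $\theta_s$ takes the value $\alpha(\frac d{ds}\rho(x_s))$ on both $e$ and $d\rho^*\alpha$. So the proof of Lemma~\ref{iso} shows that this set is isotropic. It contains $K(c\sigma+(1-c)d\rho^*)$ for $0\le c\le1$, and the two cycles are therefore equal.
\end{proof}

The connected and disconnected weights are related in the expected way.

\begin{prop}\label{exp}
We have
\[1+\sum_{z\ne0}\sum_g\nu'_g(z)u^{2g-2}v^z=\exp\Big(\sum_{z\ne0}\sum_g\nu_g(z)u^{2g-2}v^z\Big).\]
\end{prop}
\begin{proof}
Ordering the connected components gives an \'etale cover of degree $k!$ of the locus of maps with $k$ components. This cover is a disjoint union of products $M=\prod_{i=1}^kM_i$ of spaces of connected stable maps, and the cone of a product is $\prod C_i$. Let $\mu\colon\prod\pp_{\beta_i}\to\pp_\beta$ be multiplication of forms, which induces addition of cycles. By Theorem~\ref{index}, it suffices to show that $\lambda_M=\mu_*(\prod\lambda_{M_i})$.

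Let $\sigma_i$ be admissible for $M_i$, and let $\sigma$ be admissible for $M$. By multiplicativity of Euler classes, $\mu_*(\prod\lambda_{M_i})=\lambda(C,\sigma')$, where $\sigma'=(\bigoplus\sigma_i)\circ d\mu^*$. Write $d\mu^*\alpha=(\alpha_i)$. Since $\phi_\tau\circ\mu=\prod_i\phi_\tau$, the pair formed by $\alpha_i$ and the $i$th component of $\sigma(\alpha)$ lies in the set $R$ for $M_i$. The same holds for $\sigma'$, and hence along the segment joining $\sigma$ to $\sigma'$. Along this segment, $K$ stays in the set of $\alpha$ with $d\mu^*\alpha\in\prod\Lambda_{M_i}$. That set is isotropic, so $\lambda(C,\sigma)=\lambda(C,\sigma')$.
\end{proof}

\section{Comparison with Stable Pairs}\label{comparison}

In this section $M$ is $\Mb'_g(X,\beta)$ or $P_n(X,\beta)$. For a family $\cX\to B$ of complex threefolds, not necessarily compact, let $\cZ$ be the Barlet space of compact $1$-cycles in the fibers \cite{barlet}.

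\begin{convention}
As in \cite{pardon}, we use the relative spaces $\cM$ of stable maps and stable pairs for such analytic families. They are proper over $\cZ$ and carry their usual obstruction theories. Virtual classes are taken in homology and have the formal properties of \cite{bf,manolache}. See \cite[Remark 1.8]{pardon} on the passage from schemes to analytic spaces. The preceding sections do not use these spaces.
\end{convention}

\begin{thm}[{\cite[Theorem 1.7]{pardon}}]\label{pardon}
Suppose that $B$ is a manifold of dimension $r$, and that $c_1(T_{\cX/B})$ vanishes on all compact curves in the fibers. For every $\gamma\in H^{2r}_c(\cZ)$, the series
\[\sum_n\big\langle\gamma,\rho_*[P_n(\cX/B)]^\vir\big\rangle q^n\]
is a rational function. Under $-q=e^{iu}$ it becomes $\sum_g\langle\gamma,\rho_*[\Mb'_g(\cX/B)]^\vir\rangle u^{2g-2}$.
\end{thm}

\subsection{Deforming a neighborhood of a cycle}
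Fix $z\in Z_\beta$. By Lemma~\ref{span}, there are $\tau_1,\dots,\tau_r$ defined at $z$ such that the $d\log\phi_{\tau_i}$ form a basis of $T^*_zA$. Near $z$ they identify $T^*A$ with $A\times V$, where $V=\cc^r$. For $w\in V$ write $\ob(w)=\sum w_i\ob(\tau_i)$.

Choose a small disc around a smooth point of $|z|$ on each irreducible component. Cover $|z|$ by the union of these discs and by the complement of smaller closed discs. Both sets are Stein, so they have Stein neighborhoods $U'$ and $U''$ in $\bigcap U_{\tau_i}$. On $U'\cup U''$, the class $\xi_{\tau_i}$ is represented by a vector field $\eta_i$ on $U'\cap U''$. After shrinking, we reglue the two sets near the annuli by the time one flow of $\sum w_i\eta_i$. This gives a family $\cX\to B$ over a ball $B\subset V$. Its central fiber is a neighborhood of $|z|$, and its Kodaira-Spencer map is $w\mapsto\sum w_i\xi_{\tau_i}$. We may assume that $\cX$ retracts onto $|z|$, so Theorem~\ref{pardon} applies.

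We replace $\cZ$ by a neighborhood of $z$ with finitely many irreducible components, all passing through $z$. We restrict all the spaces $\cM$ to this neighborhood. The fiber of $\cZ$ over $0$ is an open neighborhood $Z^\circ$ of $z$ in $Z_\beta$. Put
\[\tilde B=\{(w,t)\in V\times\cc:tw\in B\},\]
and let $\tilde\cM$ and $\tilde\cZ$ be the pullbacks along $(w,t)\mapsto tw$. Over $t\ne0$ they are $\cM\times\cc^*$ and $\cZ\times\cc^*$. The fiber of $\tilde\cZ$ over $t=0$ is
\[Z^\circ\times V=T^*A|_{Z^\circ}.\]

The next lemma is a version with supports of the double deformation argument in \cite{kkp}.

\begin{lem}\label{special}
There are a closed substack $\cN\subset\tilde\cM$ and a class $[\cN]\in H_{2r+2}(\cN)$ with the following properties.
\begin{enumerate}
\item Over $t\ne0$, we have $\cN=\cM\times\cc^*$ and $[\cN]=[\cM]^\vir\times[\cc^*]$.
\item The fiber $\cN_0$ over $t=0$ maps into $\Lambda_M$. The intersection of $[\cN]$ with the divisor $t=0$ pushes forward to $\lambda_M$ in $H_{2r}(\Lambda_M|_{Z^\circ})$.
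\end{enumerate}
\end{lem}
\begin{proof}
Locally, $\cM$ is the zero locus of a section $\kappa(y,b)$ on $Y\times B$ which induces its obstruction theory over $B$. Let $D$ be the space \eqref{D} for $\kappa(y,0)$, with parameter $\epsilon=t$ and tautological section $e=\kappa(y,0)/t$. On $D\times V$ we have the regular section
\[\tilde\kappa=\frac{\kappa(y,tw)}t=e+\frac{\kappa(y,tw)-\kappa(y,0)}t .\]
Let $\cN$ be its zero locus. The equation $\tilde\kappa=0$ determines $e$ and implies $\kappa(y,tw)=0$. So $\cN$ is a closed subspace of $\tilde\cM$, and the two agree over $t\neq0$. If $J$ is the ideal of $\cM$ in $Y\times B$, then the ideal of $\cN$ is generated by $t^{-1}J$. Thus $\cN$ depends only on the local embedding.

The spaces $D$ are smooth charts of the deformation $\mathfrak{D}\to\cc$ of a point to the intrinsic normal cone $\mathfrak{C}_M$ \cite{kkp}. This stack is flat over $\cc$. The fiber product of two charts is the chart given by the diagonal embedding in $Y\times Y'$. Passing to that embedding adds equations $y'=h(y,b)$ for $\cM$. It adds the free coordinates $(y'-h(y,0))/t$ to $D$, and the new equations for $\cN$ solve for exactly these coordinates. Hence the local pieces glue to a closed substack $\cN\subset\tilde\cM$ with a map to $\mathfrak{D}\times V$.

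The relative tangent bundle of $D\to\mathfrak{D}$ is $tT_Y\simeq T_Y$, and $(t\partial_y)\tilde\kappa=\partial_y\kappa$. So division by $t$ gives a closed embedding
\[\mathfrak{C}_{\cN/\mathfrak{D}\times V}=[C_{\cN/D\times V}/T_Y]\hookrightarrow[N_{\cM/Y\times B}/T_Y]\big|_\cN ,\]
compatible with changes of chart. The target is the intrinsic normal sheaf of $\cM$ over $B$. The obstruction theory of $\cM$ embeds it in a vector bundle stack $\mathfrak{E}$. This gives a perfect obstruction theory for $\cN$ over $\mathfrak{D}\times V$, and we let $[\cN]$ be its virtual class. Over $t\ne0$ it is a rescaling of the original theory, which proves (1).

At $t=0$ we have $\tilde\kappa=e+\partial_b\kappa(y,0)w$. The second term represents the obstruction to deforming along $w$, which is $\ob(w)$ up to sign. The sign is irrelevant because $C$ is a cone. So $\cN_0$ consists of the pairs $(x,w)$ for which $\ob(w)$ lies in the image of $C_x$, and it maps into $\Lambda_M$.

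Virtual classes commute with intersection with $t=0$ \cite[Theorem 4.3]{manolache}. The result is therefore the refined pullback of $[\mathfrak{C}_M\times V]$ by the zero section of $\mathfrak{E}$, taken along the map $e+\partial_b\kappa\,w$. On the atlas $E\to\mathfrak{E}$, this is the localized Euler class on $C\times V$ of $e-\sigma(w)$, for a continuous lift $\sigma$ of the obstruction. The class does not depend on the lift, because $C$ is invariant under the difference of two lifts. Taking an admissible lift gives $\lambda_M$.
\end{proof}

\begin{lem}\label{dim}
We have $\dim\cZ\le r$.
\end{lem}
\begin{proof}
Every cycle is the image of a stable map from a disjoint union of smooth curves. So $\cZ$ is the union of the closed analytic sets $\rho(\Mb'_g(\cX/B))$, $g\in\zz$. Each irreducible component $W$ of $\cZ$ lies in one of them. Take $M=\Mb'_g(X,\beta)$ for this $g$.

Let $\tilde W$ be the closure of $W\times\cc^*$ in $\tilde\cZ$. Its fiber over $t=0$ contains $(z,0)$, and so has dimension $\dim W$. Since $\cN$ is proper over $\tilde\cZ$, its image contains $\tilde W$. By Lemma~\ref{special}(2) the fiber lies in $\Lambda_M$, which has dimension at most $r$.
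\end{proof}

\subsection{Proof of Theorem~\ref{main2}}
Let $W_1,\dots,W_p$ be the components of $\cZ$ of dimension $r$. Let $\Theta_j$ be the divisor of $t$ on $\tilde W_j$. It is an $r$-dimensional conic cycle in $T^*A|_{Z^\circ}$, and it is Lagrangian by the proof of Lemma~\ref{dim}. These cycles do not depend on $M$. By Lemma~\ref{dim}, for every $M$ we can write
\[\rho_*[\cM]^\vir=\sum_{j=1}^pm_j(M)[W_j],\qquad m_j(M)\in\qq.\]

The image of $\cN$ in $\tilde\cZ$ has dimension at most $r+1$, and its fiber over $t=0$ has dimension at most $r$. So the pushforward of $[\cN]$ to this image is a cycle with no component in $t=0$. By Lemma~\ref{special}(1) it is $\sum m_j(M)[\tilde W_j]$. Intersecting with $t=0$ and using Lemma~\ref{special}(2), we get $\lambda_M=\sum m_j(M)\Theta_j$ over $Z^\circ$.

Put $c_j=(\Eu\Theta_j)(z)$. By Definition~\ref{weight} and Proposition~\ref{pairs},
\begin{equation}\label{finite}
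\nu'_g(z)=\sum_{j=1}^pc_j\,m_j\big(\Mb'_g(X,\beta)\big),\qquad P_{n,z}=\sum_{j=1}^pc_j\,m_j\big(P_n(X,\beta)\big)
\end{equation}
for all $g$ and $n$. Let $\gamma_j\in H_c^{2r}(\cZ)$ be the class of a general point of $W_j$, so that $m_j(M)=\langle\gamma_j,\rho_*[\cM]^\vir\rangle$. Apply Theorem~\ref{pardon} to $\gamma=\sum c_j\gamma_j$. By \eqref{finite}, the series $\sum_nP_{n,z}q^n$ is rational and equals $\sum_g\nu'_g(z)u^{2g-2}$. Proposition~\ref{exp} now gives the formula in the theorem.

Taking logarithms expresses $\nu_g(z)$ through the numbers $P_{n,z'}$ with $z'\le z$. The Behrend function is a local analytic invariant, so these numbers depend only on a neighborhood of $|z|$. In particular $\nu_g$ is independent of $\Omega$ and of the embedding in $\pp^N$. \qed

\section{Torus Actions and Examples}\label{examples}

Suppose a torus $T$ acts on $X$ and the fixed locus $Z_\beta^T$ is compact. Then the fixed locus in $\Mb_g(X,\beta)$ is compact. The virtual localization formula \cite{gp} defines a residue invariant $N^T_{g,\beta}$.

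\begin{prop}\label{torus}
If $T$ preserves $\Omega$, then $N^T_{g,\beta}=\chi(Z_\beta^T,\nu_g)=\chi(Z_\beta,\nu_g)$.
\end{prop}
\begin{proof}
Choose the embedding of $X$, the open set $A$ and the bundle $E$ equivariantly. Since $T$ preserves $\Omega$, it preserves $R$. Averaging over the maximal compact subgroup gives an admissible $\sigma$ which is equivariant for that subgroup. So $\lambda_M$ is invariant, and $0^!\lambda_M=\rho_*[M]^\vir$ holds in equivariant homology.

It remains to show that the residue integral of $0^!L$ is $\chi(Z_\beta^T,\Eu L)$ for every invariant Lagrangian cycle $L$ over $Z_\beta$. By equivariant resolution and induction on the support, it suffices to treat $L=(-1)^{\dim S}\mu_*[T^*_SS]$, where $S$ is smooth and $\mu\colon S\to Z_\beta$ is proper and equivariant. By Lemma~\ref{zero}, the integral is then that of the equivariant Euler class of $T_S$, which is $\chi(S^T)$. This equals $\chi(\mu^{-1}(Z_\beta^T))$, and so equals $\chi(Z^T_\beta,\Eu L)$ by Theorem~\ref{index}(2). The last equality in the statement holds because $\nu_g$ is invariant.
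\end{proof}

\begin{ex}
Let $X$ be the total space of $L\oplus(K_\Sigma\otimes L^{-1})$ over a smooth projective curve $\Sigma$. Let $\cc^*$ act on the two summands with weights $1$ and $-1$. The only fixed cycle of degree $d$ is $d[\Sigma]$. So the antidiagonal residue invariants computed by Bryan and Pandharipande \cite{bp} are the values $\nu_g(d[\Sigma])$.
\end{ex}

\begin{ex}\label{cubic}
Let $X$ be the total space of $K_{\pp^2}$, and let $\Sigma\subset\pp^2$ be an integral cubic. Near the fiber over $[\Sigma]$, the space $P_n(X,3)$ is the relative Hilbert scheme of $n$ points on plane cubics, which is smooth of dimension $9+n$ \cite{pt2}. For $n\geq1$ the fiber is a $\pp^{n-1}$-bundle over $\Sigma$. Hence
\[\sum_nP_{n,[\Sigma]}q^n=-1+\chi(\Sigma)\frac q{(1+q)^2}.\]
Theorem~\ref{main2} gives $\nu_0([\Sigma])=\chi(\Sigma)$. This is $0$, $1$ or $2$ according as $\Sigma$ is smooth, nodal or cuspidal.

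On the other hand, $\Mb_0(X,3)=\Mb_0(\pp^2,3)$ is smooth of dimension $8$. Over a nodal or cuspidal cubic it has a single point, with no automorphisms. Its Behrend function would give weight $1$ to both curves.
\end{ex}

\end{document}
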